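\documentclass[10pt,a4paper,oneside]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\bb}{\mathfrak b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Tr}{\operatorname{Tr}}

\title{A classification of unitals in Desarguesian planes of large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $h\ge1$ and every sufficiently large prime $p$, we prove that each unital in the projective plane over $\F_{q^2}$, where $q=p^h$, is a Buekenhout--Metz unital.
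\end{abstract}

\maketitle

\section{Introduction}

A rational line that does not lie on a Hermitian variety over $\F_{q^2}$ meets it in $1$ or $q+1$ points. Much of what is known about these varieties and their codes rests on this fact, including the proof of S{\o}rensen's conjecture by Beelen, Datta and Homma \cite{BDH}. It is natural to ask how much geometry this intersection property forces by itself. The basic case is the plane. A \emph{unital} is a set of $q^3+1$ points of $\PP^2(\F_{q^2})$ that meets every line in $1$ or $q+1$ points. If $Q:\F_{q^2}\to\F_q$ is an anisotropic quadratic form over $\F_q$, then
\begin{equation}\label{BM}
U_Q=\{(x:y:1)\mid y+y^q=Q(x)\}\cup\{(0:1:0)\}
\end{equation}
is a unital. Sets projectively equivalent to some $U_Q$ are called \emph{orthogonal Buekenhout--Metz unitals} \cite{Bu,Me}. The choice $Q(x)=x^{q+1}$ gives the Hermitian curve. The only other known unitals come from applying Buekenhout's construction to Tits ovoids, in characteristic two. The following is the central open problem of the subject; see \cite{BE}.

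\begin{question}\label{q}
Does every unital in $\PP^2(\F_{q^2})$ arise from Buekenhout's construction?
\end{question}

The answer is affirmative for $q\le4$, by computer for $q=3,4$ \cite{PR,BBPW}. For general $q$, the published characterizations that we know of all assume further structure. The unital is required to be a curve of degree $q+1$ \cite{HSTV}, to lie in the code of the plane \cite{BBW}, to have many Baer sublines through a point \cite{QC,COP,RV}, or to be a union of conics \cite{DS}. We make no such assumption, and answer Question \ref{q} for every exponent once the characteristic is large.

\begin{theorem}\label{main}
For every $h\ge1$ there is a number $p_0(h)$ with the following property. If $p>p_0(h)$ is prime and $q=p^h$, then every unital in $\PP^2(\F_{q^2})$ is an orthogonal Buekenhout--Metz unital.
\end{theorem}

The main difficulty is that a unital comes with no equations. We regard the plane as a variety of dimension $4h$ over $\F_p$. In Section \ref{red} we isolate parts of the unital that are dense in varieties of bounded degree. In Section \ref{low} we analyse those of dimension less than $3h$, and deduce that the whole unital lies on a variety of dimension $3h$ and bounded degree. In Section \ref{top} we show that its main component is a threefold over $\F_q$, and in Section \ref{end} we determine this threefold.

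Several tools are adapted from elsewhere. The $p$-adic study of unitals goes back to \cite{BBW,Ch}. Section \ref{red} is in the spirit of Walsh \cite{W}. It uses the Frobenius roots of \cite{BMS}, a Hilbert function estimate of the kind found in \cite{CP}, and the method of Stepanov and St\"ohr--Voloch \cite{SV}. Lemma \ref{key} uses Frobenius jets as in \cite{MS}.

\section{Preliminaries}

We fix $h$ and put $n=2h$, $q=p^h$ and $K=\F_{q^2}$. Let $U$ be a unital. A point $P\in U$ lies on one tangent $t_P$, and any other point lies on $q+1$ tangents. So the tangents form a unital $U^*$ of the dual plane, whose dual is $U$. Completing the square shows, for odd $q$, that the dual of $U_Q$ is again of the form \eqref{BM}.

For a function $g$ on points, put $\R g(\ell)=\sum_{P\in\ell}g(P)$, and let $\mu$ be the average of $\R g$. Double counting gives
\begin{align}
\sum_\ell|\R g(\ell)-\mu|^2&\le q^2\sum_P|g(P)|^2,\label{var}\\
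\sum_{\ell\in U^*}\R g(\ell)&=(q+1)\sum_Pg(P)-q\sum_{P\in U}g(P).\label{tan}
\end{align}

\begin{lemma}\label{moment}
Let $x,y$ be any affine coordinates, and let $A,B,A+B\not\equiv0\pmod{q^2-1}$. If adding $A$ and $B$ in base $p$, modulo $q^2-1$, takes fewer than $h$ carries, then the sum of $x^Ay^B$ over the affine points of $U$ is zero.
\end{lemma}

\begin{proof}
Let $\omega$ be the Teichm\"uller character, with all its powers extended by zero. Summing over the affine points of $U$, we have
$$\sum_{m\in K^*}\omega^{-A}(m)\sum_{(x,y)}\omega^{A+B}(y+mx)=\pm J(\omega^{-A},\omega^{-B})\sum_{(x,y)}\omega^A(x)\omega^B(y),$$
where $J$ is the Jacobi sum. Parallel lines contain the same number of affine points of $U$ modulo $q$, so the left side is divisible by $q$. By Stickelberger's theorem, the $p$-adic valuation of the Jacobi sum is the number of carries.
\end{proof}

From now on we assume that Theorem \ref{main} fails. Choose a counterexample $U$ for each of infinitely many primes $p$, and a non-principal ultrafilter on these primes. The symbols $O$, $o$, $\gg$ refer to this ultrafilter, and \emph{almost all} means all but a proportion $o(1)$. Let $\F$ and $\K$ be the ultraproducts of the fields $\F_p$ and $\overline\F_p$. A \emph{variety} is a variety over $\K$, or equivalently a sequence of varieties over $\overline\F_p$ of bounded complexity. Since $\K$ is algebraically closed of characteristic zero, \L o\'s's theorem lets us apply results from characteristic zero to such sequences. An \emph{$\F$-variety} is a geometrically irreducible variety defined over $\F$. Rational points are $\F_p$-points, and all counts refer to them. A set is \emph{definable} if it is given by one formula in the language of rings, with parameters. We use the following results.

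\begin{enumerate}
\item[(a)] (Lang--Weil) An $\F$-variety of dimension $k$ has $(1+o(1))p^k$ rational points. The rational points of any variety lie on finitely many $\F$-varieties inside it. The component through a smooth rational point of a variety defined over $\F$ is an $\F$-variety.
\item[(b)] \cite{CDM} A definable set is a finite union of images of the sets of rational points of $\F$-varieties under quasi-finite maps. In particular, if it has $O(p^k)$ points, it lies on a variety of dimension at most $k$.
\item[(c)] \cite[Lemma 5]{T} If $E\subset V\times V$ is definable, then $V$ has a finite partition into definable sets $V_i$ such that $|E\cap(A\times B)|=d_{ij}|A||B|+o(|V|^2)$ for all $A\subset V_i$ and $B\subset V_j$, with $d_{ij}$ independent of $A$ and $B$.
\end{enumerate}

Let $\Pi$ and $\Pi^*$ be the Weil restrictions to $\F_p$ of the plane and its dual. Geometrically $\Pi=\prod_{i\in\mathbb Z/n}\PP^2$, with affine coordinates $x_i,y_i$ that take the values $x^{p^i},y^{p^i}$ at rational points. A point $\ell\in\Pi^*$ is a product of lines $\ell_i$. Frobenius shifts the indices by one. For $S\subset\mathbb Z/n$, a subscript $S$ denotes projection to the factors in $S$. For an $\F$-variety $Y\subset\Pi$, averaging over the shifts of a transcendence basis of coordinates gives
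\begin{equation}\label{avg}
\dim Y_S\ge |S|\dim Y/n.
\end{equation}
The analogous inequality holds for ranks in a shift-invariant matroid on $\mathbb Z/n$.

If $Y\ne\Pi$, then by symmetry a general conormal vector of $Y$ at a general point $P$ has all $n$ components nonzero. It therefore determines an $\ell\in\Pi^*$ through $P$. We write $Y^\vee$ for the closure of the set of these $\ell$.

\begin{lemma}\label{fourier}
Let $Y\subset\Pi$ be a closed $\F$-variety of dimension $k$, with $n\le k\le3h$. Let $g=1_Y$, or let $g$ count the rational preimages under an \'etale map from an $\F$-variety to $Y$. There are a function $t$ on the rational points of $Y$, a number $c=(1+o(1))p^{k-n}$, and finitely many irreducible varieties $Y^\sharp_j\supset Y^\vee$ such that:
\begin{enumerate}
\item[(i)] $\sum|t-g|^2=O(p^{k-1})$, and $\R t=c$ outside $\bigcup_jY_j^\sharp$;
\item[(ii)] $\sum_{\ell\in V}|\R t(\ell)-c|^2=O(p^{k+n-1})$ if the closed variety $V$ contains no $Y_j^\sharp$.
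\end{enumerate}
For $g=1_Y$ there is only one such variety, denoted by $Y^\sharp$.
\end{lemma}

\begin{proof}
Let $\hat Y\subset(\mathbb A^3)^n$ be the multicone over $Y$, of dimension $k+n$. On a dense open set, $g$ is the trace function of a local system with finite monodromy. Let $t$ be the trace function of its intermediate extension to $\hat Y$. The Fourier transform of $t$ at a nonzero rational vector above $\ell$ is $q^2(\R t(\ell)-c)$, where $q^2c=\sum_Pt(P)-t(0)$.

The Fourier transform preserves purity and takes geometrically simple perverse sheaves to geometrically simple ones \cite{KL}. All the sheaves here have bounded complexity \cite{SFFK}. Let the $Y_j^\sharp$ correspond to the supports of the transforms of the simple summands. Consider a pure intermediate extension with support of dimension $s$ and generic Frobenius eigenvalues of modulus $\lambda$. Its traces on a stratum of dimension $e<s$ are $O(\lambda p^{(s-e-1)/2})$ \cite{BBD}. Applying this before and after the transform gives the estimate for $c$, (i) and (ii).

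Away from the origin, the transform of a homogeneous sheaf is its projective Radon transform, up to constant sheaves. The latter acts on singular supports by the Legendre transform \cite[Lemma 3.3]{Be}. The singular support of each summand contains the conormal variety of $\hat Y$. Hence $Y_j^\sharp\supset Y^\vee$.
\end{proof}

By (i) and \eqref{var}, the sum of $|\R(t-g)|^2$ over any $O(q^3)$ lines is $o(p^{k+n})$.

\begin{lemma}\label{tight}
Let $Y\subset\Pi$ be an $\F$-variety of dimension $k<3h$ with $|Y\cap U|\gg p^k$. Let $\Z$ be an $\F$-variety of pairs $(P,\ell)$ with $P\in Y\cap\ell$, and suppose that $\dim\Z\ge k+h$. Then the general fibre of $\Z$ over its image in $\Pi^*$ has dimension less than $h$.
\end{lemma}

\begin{proof}
We may take $Y$ closed. Let $V$ be the closure of the image, and suppose that the fibres have dimension $w\ge h$. The average of $\R1_Y$ is $o(q)$, so \eqref{var} gives $\dim\Z+w\le k+n$. Thus $w=h$ and $\dim V=k$, and $\gg p^k$ lines of $V$ contain $\gg q$ points of $Y$. Some point lies on $\gg q$ of these lines, so $k\ge n$. Lemma \ref{fourier}(ii), with $g=1_Y$, now gives $Y^\sharp\subset V$. By \eqref{tan} and Cauchy--Schwarz,
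$$-q|Y\cap U|+o(qp^k)=\sum_{\ell\in U^*}(\R t(\ell)-c)=\sum_{\ell\in U^*\cap V}(\R1_Y(\ell)-c)+o(qp^k).$$
This is impossible, since $\R1_Y\ge0$ and $c=o(q)$.
\end{proof}

\begin{definition}
A \emph{carrier} of $U$ is a minimal closed subvariety of $\Pi$ containing $\gg q^3$ points of $U$.
\end{definition}

Carriers are $\F$-varieties of dimension at least $3h$. Two distinct carriers share $o(q^3)$ points of $U$, so there are at most countably many.

\section{Reduction to varieties of bounded degree}\label{red}

\begin{definition}
A closed $\F$-variety $Y\subset\Pi$ is a \emph{piece} of $U$ if there is a multihomogeneous polynomial $F$ of degree $o(p)$ such that the set $Z=\{P\in U\mid F(P)\ne0\}$ lies on $Y$ and has $\gg p^{\dim Y}$ points.
\end{definition}

To find pieces we need a way of isolating a component of a zero set.

\begin{lemma}\label{isolate}
Let $\bb\subset\overline\F_p[z_1,\dots,z_m]$ be an ideal generated in degree at most $\delta$, and let $Z\subset V(\bb)$ be finite and nonempty. There are a component $Y$ of $V(\bb)$, a polynomial $F_1$ of degree at most $m\delta+1$, and an ideal $\bb'$ generated in degree at most $m\delta+1$, such that
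$$\emptyset\ne Z\setminus V(F_1)\subset V(\bb')\setminus V(F_1)\subset Y.$$
If $Y\subset V(\bb')$, then $\bb'$ generates the ideal of $Y$ at the generic point of $Y$.
\end{lemma}

\begin{proof}
Let $r$ be a large power of $p$. Write $\mathfrak c^{[r]}$ for the ideal generated by the $r$-th powers of the elements of $\mathfrak c$. Any polynomial has a unique expression $G=\sum G_\alpha^rz^\alpha$ with $0\le\alpha_i<r$, and $G\in\mathfrak c^{[r]}$ if and only if all $G_\alpha\in\mathfrak c$.

Put $\mathfrak a=\bigcap_{P\in Z}\mathfrak m_P^{[r]}$. As $\bb^{mr}\subset\mathfrak a$, there is $G\notin\mathfrak a$ of degree at most $mr\delta$ with $\bb G\subset\mathfrak a$. The ideal $\bb$ contains a product of its minimal primes. So, after multiplying $G$ by a polynomial whose degree is bounded independently of $r$, we have $G\notin\mathfrak a$ and $\pp G\subset\mathfrak a$ for one such prime $\pp$. Put $Y=V(\pp)$. Let $F_1$ be a $G_\alpha$ that does not vanish on all of $Z$. Let $\bb'$ be generated by all $(fG)_\alpha$, where $f$ runs through fixed generators of $\pp$. The degree bounds hold for large $r$, and $Z\subset V(\bb')$. If $P\in V(\bb')\setminus Y$, then $G\in\mathfrak m_P^{[r]}$, so $F_1(P)=0$.

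Suppose that $\bb'\subset\pp$, but that $\bb'$ does not generate $\pp$ in the local ring at $\pp$. There $\bb'\subset(s_1^2,s_2,s_3,\dots)$ for some regular parameters $s_i$. From $\pp G\subset\bb'^{[r]}$ we get $G\in(s_1^{2r-1},s_2^r,s_3^r,\dots)$. Since $\pp^{[r]}$ is primary, $G\in\pp^{[r]}$. Then $F_1$ vanishes on $Y$, a contradiction.
\end{proof}

\begin{proposition}\label{piece}
Let $V_1,V_2,\dots$ be closed subvarieties of $\Pi$, no finite number of which cover $U$. Then $U$ has a piece that is contained in no $V_i$.
\end{proposition}

\begin{proof}
We work in an affine chart $\mathbb A^{4h}$ over $\F_p$, and for the moment allow algebraic sets of unbounded degree. A diagonal argument gives a chart and a polynomial $F_0$ of degree $o(p)$ that vanishes on every $V_i$ but not on the affine part of $U$. Consider pairs $(F,\bb)$, where $F$ is a multiple of $F_0$ of degree $o(p)$, the ideal $\bb$ is generated in degree $o(p)$, and
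$$\emptyset\ne Z:=(U\cap\mathbb A^{4h})\setminus V(F)\subset V(\bb).$$
Choose a pair with $k=\dim(V(\bb)\setminus V(F))$ minimal. By Lemma \ref{isolate} and minimality, we may assume that $V(\bb)\setminus V(F)$ is dense in an irreducible set $Y$, along which $\bb$ is generically reduced.

By minimality again, a polynomial of degree $o(p)$ that vanishes on $Z$ vanishes on $Y$. Applied to the conjugates of the generators of $\bb$, this shows that $Y$ is defined over $\F_p$. It also shows that the statement persists up to degree $\varepsilon p$ for some fixed $\varepsilon>0$. Put $\Delta=\deg Y$. Choose $f_1,\dots,f_{4h-k}$ over $\F_p$, of degree at most $\delta=o(p)$, that vanish on $Y$ and have generically independent differentials there.

In general linear coordinates $(u,v)\in\mathbb A^k\times\mathbb A^{4h-k}$, the set $Y\cap\{u=0\}$ consists of $\Delta$ simple zeros of the system $f_i(0,v)=0$. For such a zero $a$, write $f_i(0,v)=\sum_jM_{ij}(v)(v_j-a_j)$. Then $\det M$ vanishes at the other zeros but not at $a$. These $\Delta$ determinants have degree $O(\delta)$, and on $Y$ they are linearly independent over $\overline\F_p[u]$. Counting polynomials of degree at most $\varepsilon p$ therefore gives
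\begin{equation}\label{rich}
|Z|\gg\Delta p^k.
\end{equation}

It remains to bound $\Delta$, and we may assume $k\ge1$. Recall that an algebraic set of dimension at most $j$ and total degree $\Delta'$ has at most $\Delta'p^j$ rational points. So a polynomial of degree $o(p)$ that is nonzero on $Y$ vanishes at $o(\Delta p^k)$ of its points. Now take $(u,v)$ over $\F_p$ with $D=\det(\partial f/\partial v)$ nonzero on $Y$, and let $\theta$ be one of the $v_j$. Fix a large integer $e$. Let $\mathcal V_s$ be the space of polynomials $E(u,\theta)$ of degree at most $e$, with coefficients in $\F_p(Y)$, whose Taylor series along $Y$ at the generic point has order at least $s$. We can choose $s$ with $\mathcal V_{s+1}\neq0$ and $s/e$ as large as we like, by counting monomials. The linear equations defining $\mathcal V_s$ and $\mathcal V_{s+1}$ have coefficients of degree $O(\delta)$.

Suppose that $E\in\mathcal V_s\setminus\mathcal V_{s+1}$. We may assume that its coefficients are polynomials of degree $O(\delta)$. After a linear change of $u$, its $s$-th Taylor coefficient $E_s$ in the direction $u_1$ is nonzero. The polynomial $E(u^p,\theta^p)$ has degree at most $(e+1)p$. At a rational point with $DE_s\ne0$, it vanishes to order exactly $s$ along the curve in $Y$ on which $u_2,\dots,u_k$ are constant. By B\'ezout's theorem there are at most $\Delta p^k(e+1)/s$ such points. This contradicts \eqref{rich} for large $e$.

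So $\mathcal V_s=\mathcal V_{s+1}$, and this space is stable under differentiating coefficients. The entries of its reduced echelon basis are then $p$-th powers $\phi^p=A/B$, where $A,B$ have degree $O(\delta)$. Suppose that $\phi$ is not constant. For each $\lambda\in\F_p$, the divisor of $A-\lambda B$ on $Y\setminus V(DB)$ is divisible by $p$, so its support has degree $O(\delta\Delta/p)$. These supports contain $O(\delta\Delta p^{k-1})$ rational points in all, again contradicting \eqref{rich}. Hence each $v_j$ satisfies an equation of degree at most $e$ with $u$ on $Y$, and $\Delta\le e^{4h}$. Finally, homogenize $F$ and multiply it by the equation of the boundary of the chart.
\end{proof}

\section{The case of a piece of dimension less than $3h$}\label{low}

In the next two results, $Y$ is a piece of dimension $k<3h$, with associated $F$ and $Z$. We choose the affine coordinates $x,y$ generic with respect to $Y$. By \eqref{avg} and Rado's transversal theorem, applied to the spaces $\langle dx_i,dy_i\rangle$, the $x_i$ have transcendence degree $\min(k,n)$ on $Y$. If $k\ge n$, let $\mathcal M$ be the algebraic matroid of the $y_i$ over $\K(x_0,\dots,x_{n-1})$. It is shift-invariant and has rank $k-n\le h-1$.

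Let $\T$ be the family of nonempty sets $T\subset\mathbb Z/n$ such that each component of a general fibre of $Y\to Y_{T^c}$ has dimension $|T|$ and meets a general product of lines $\ell_T$ in exactly one point. This family is shift-invariant.

\begin{lemma}\label{key}
We have $k\ge n$. If $N$ spans $\mathcal M$ and $|N|\le h-1$, then some $T\in\T$ is disjoint from $N$.
\end{lemma}

\begin{proof}
If $k\ge n$, put $S=N^c$, and let $u$ be a transcendence basis consisting of all the $x_i$ and some $y_i$ with $i\in N$. If $k<n$, put $N=\emptyset$, and choose a transcendence basis $u=(x_i)_{i\in S}$. For $x_a$ in $u$, let $\partial_a$ be the corresponding partial derivative. Draw an arrow $i\to a$ if $i\ne a$ and $(\partial_ax_i,\partial_ay_i)\ne0$. Call a strongly connected component of this graph \emph{initial} if no arrow enters it.

\smallskip\noindent
{\bf Claim.} There is an initial component $T\subset S$ with $\partial_a^2y_a=0$ for all $a\in T$.
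\smallskip

Suppose not. In each initial component inside $S$, choose a \emph{root} $a$ with $\partial_a^2y_a\ne0$. List the other elements of $S$ as $b_1,b_2,\dots$ in such a way that $b_s$ receives an arrow from an index outside $S$, from a root, or from an earlier $b_r$.

We expand functions at a second, generic point of $Y$, marked by primes, in the variables $\tau=u-u'$. Give $\tau_a$ weight $1$ if $a$ is a root. Give the $\tau_{b_s}$ strictly increasing weights in the interval $(3,4)$, and give the remaining variables weight $3$. For a root $a$, put $g_a=y_a-y_a'-(\partial_ay_a)'\tau_a$. There are no arrows between roots, so the unique term of least weight in $g_a$ is a multiple of $\tau_a^2$. For $b_s$, take a coordinate $z$ at the tail of the chosen arrow with $\partial_{b_s}z\ne0$. Subtract from $z$ those terms of its series that have weight less than $4$ and involve no $\tau_{b_r}$ with $r\ge s$. The resulting polynomial $g_{b_s}$ involves none of the factors $b_r$ with $r\ge s$. Its unique term of least weight is a multiple of $\tau_{b_s}$.

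Form a product of powers of these polynomials. Choose the exponents rapidly increasing, from the last $b_s$ back to the roots, and clear denominators. We obtain a polynomial $g$ with coefficients in $\K[Y]$ and a unique term $c'\tau^\nu$ of least weight, such that
\begin{equation}\label{gain}
\nu_i>\deg_{(x_i,y_i)}g\qquad\text{for all }i\in S.
\end{equation}

Now pass to characteristic $p$, and let $L=\overline\F_p(Y)$. Let $M=\lfloor\eta p\rfloor$ with $\eta>0$ small and fixed, and put
$$E=g^M\prod_l\tau_l^{\,p-1-M\nu_l}=\sum_je_j\otimes e_j'.$$
Here the $e_j$ are monomials in the first point, and the $e'_j$ are polynomials of degree $O(p)$ in the second. By \eqref{gain}, each $e_j$ has degree at most $p-1-M$ in every factor outside $N$, and its total degree is $O(p)$. In $L\otimes_{L^p}L=L[\tau]/(\tau_l^p)_l$ we have $E=c'^M\prod\tau_l^{p-1}$, since a monomial of larger weight has an exponent at least $p$.

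For $f=\sum_{0\le\alpha_l<p} f_\alpha^pu^\alpha\in L$, put $\mathcal C(f)=f_{(p-1,\dots,p-1)}$. Apply the well-defined map $a\otimes b\mapsto a\,\mathcal C(bf)^p$ to $E$. As $(a-b)^{p-1}=\sum_r a^rb^{p-1-r}$, we get
\begin{equation}\label{repro}
c^Mf=\sum_je_j\,\mathcal C(e'_jf)^p.
\end{equation}
Let $\theta$ be a primitive element of $L$ over $\overline\F_p(u)$ of bounded degree, and let $(\theta_r^*)$ be the basis dual to $(\theta^r)$ under the trace. Then $\mathcal C(f)=\sum_r\mathcal C(\Tr(f\theta_r^{*p}))\theta^r$. It follows that $\mathcal C$ takes polynomials of degree $O(p)$ to polynomials of bounded degree divided by a common denominator $D$ of bounded degree.

Since $|Z|\gg p^k$, there is an affine point $(x',y')\in Z$ at which $cDxy\ne0$. Let $f$ be its indicator $(1-(x-x')^{q^2-1})(1-(y-y')^{q^2-1})$, which has degree $O(p)$ in the $x_i,y_i$. On rational points, the $p$-th power of a polynomial of bounded degree is again a polynomial of bounded degree. So by \eqref{repro}, the function
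$$F\,c^MD^pf\prod_ix_iy_i$$
agrees on the affine part of $U$ with a polynomial of degree $O(p)$, divisible by $\prod x_iy_i$, whose degree in each factor outside $N$ is at most $(1-\eta/2)p$. Write one of its monomials as $x^Ay^B$. Outside $N$, the base $p$ digits of $A$ and $B$ exceed the exponents of $x_i$ and $y_i$ by $O(1)$. Thus $A,B,A+B\not\equiv0$, and carries in $A+B$ occur only at positions in $N$. By Lemma \ref{moment}, the function sums to zero. But it is nonzero at exactly one point of $U$. This proves the claim.

The coordinates outside $T$ are killed by $\partial_a$ for $a\in T$, so $\dim Y_{T^c}=k-|T|$. By \eqref{avg}, this forces $k\ge n$. Let $W$ be a component of a general fibre over $Y_{T^c}$. Strong connectivity gives $\dim W_I\ge|I|+1$ for $\emptyset\ne I\subsetneq T$. Fix $a\in T$, and cut $W$ successively by general lines in the factors $T\setminus\{a\}$. By Rado's theorem, the image in the factor about to be cut is two-dimensional at each step. By Bertini's theorem, the result is an irreducible curve. Since the coordinates are generic and $\partial_a^2y_a=0$, its image in the factor $a$ is a line. So all points of $W\cap\ell_T$ have the same $a$-th component. This holds for every $a\in T$, whence $T\in\T$.
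\end{proof}

For a carrier $X'$ of $U^*$, let $E(X')$ be the set of rational points $P$ whose pencil does not meet $X'$ transversally at any smooth rational point of $X'$.

\begin{proposition}\label{except}
There is a carrier $X'$ of $U^*$ such that $E(X')$ contains all rational points of a dense open subset of $Y$.
\end{proposition}

\begin{proof}
Choose a smooth dense open set $Y^\circ\subset Y$ over $\F$ with the following property. For each $T\in\T$, the projection to $Y_{T^c}$ factors as a smooth map $Y^\circ\to B_T$ with irreducible fibres onto a smooth variety, followed by a quasi-finite map. Let $I=\{(P,\ell)\mid P\in Y^\circ\cap\ell\}$, and let $I'_T$ be the analogous variety of incident pairs $(b,\ell_{T^c})$ with $b\in B_T$. The map
$$I\longrightarrow I'_T\times\Pi^*_T$$
is birational by the definition of $\T$. By Zariski's main theorem, it is an open immersion where it is quasi-finite. Let $I_T^\circ\subset I$ be the open set where this holds for $T$ and all its shifts. It is defined over $\F$. The shifts of $T$ cover all indices, so $I_T^\circ\to\Pi^*$ is smooth.

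We show that the nonempty fibres of this map are irreducible. The algebraic closure of $\K(\Pi^*)$ in $\K(I)$ is pulled back from $\Pi^*_{T^c}$, and likewise for every shift of $T$. So it has no branch divisor. As $\Pi^*$ is simply connected, the geometric generic fibre is irreducible. Next, the fibre over any $\ell$ is open in the fibre of $I_T'$ over $\ell_{T^c}$. Hence its number of components cannot drop when $\ell_T$ is replaced by a generic value. Doing this for each shift in turn leads to the generic fibre, which proves the assertion.

Let $\Omega\subset\Pi^*$ be the union of the open images of the $I_T^\circ$. A rational line in $\Omega$ contains at least $(1-o(1))p^{k-n}$ points of $Y$. If almost all tangents were in $\Omega$, then \eqref{tan} would give $|Y\cap U|=o(p^k)$. So the complement of $\Omega$ contains a carrier $X'$ of $U^*$.

Suppose that some rational point of $Y^\circ$ is not in $E(X')$. Then the restriction of $I$ to $X'$ has a smooth rational point, at which its dimension is $k+\dim X'-n\ge k+h$. Let $\Z$ be the component through that point, and let $(P,\ell)$ be the generic point of $\Z$. The algebraic matroid $\mathcal M'$ of the $P_i$ over $\K(\ell)$ is shift-invariant. By Lemma \ref{tight}, its rank is at most $h-1$.

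The rank functions of the duals of $\mathcal M$ and $\mathcal M'$ are both at least $(h+1)|S|/n$ on each set $S$. By Edmonds' matroid intersection theorem, the duals have a common independent set of size $h+1$. Its complement $N$ has size $h-1$ and spans both $\mathcal M$ and $\mathcal M'$. Lemma \ref{key} gives $T\in\T$ disjoint from $N$. Then $P$ is algebraic over $(\ell,P_{T^c})$. As $\Z$ is a component of the restriction of $I$ to $X'$, the map $I\to I'_T\times\Pi_T^*$ is quasi-finite at $(P,\ell)$. The same holds for the shifts of $T$, because $\Z$ is defined over $\F$. So $\ell\in\Omega\cap X'$, a contradiction.
\end{proof}

\begin{corollary}\label{alg}
Each of $U$ and $U^*$ lies on a variety of dimension $3h$.
\end{corollary}

\begin{proof}
Let $X'$ be a carrier of $U^*$. By the dual of \eqref{var}, all but $O(q^3)$ points lie on at least $q/2$ lines that are smooth points of $X'$. If the pencil of $P$ is not transversal to $X'$ at such a line, then a nonzero rational conormal vector there determines $P$. So there are $O(p^{4h-1})$ non-transversal flags, and $|E(X')|=O(q^3)$. By (b), $E(X')$ lies on a variety of dimension at most $3h$.

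Suppose that $U$ lies on no variety of dimension $3h$. Proposition \ref{piece} gives a piece that lies on none of these varieties and is not a carrier of $U$. Its dimension must be less than $3h$, contradicting Proposition \ref{except}. The same argument applies to $U^*$.
\end{proof}

\section{The structure of the carriers}\label{top}

By Corollary \ref{alg}, each of $U$ and $U^*$ has finitely many carriers. They have dimension $3h$ and contain almost all of its points.

\begin{lemma}\label{definable}
If $X$ is a carrier of $U$, then $U\cap X$ differs from a definable set in $o(q^3)$ points.
\end{lemma}

\begin{proof}
The number of tangents through $P$ is $q+1-q1_U(P)$. By \eqref{var}, sets of $O(q^3)$ points and $O(q^3)$ lines have $O(q^4)$ incidences, and $o(q^4)$ if one of the sets has size $o(q^3)$. So, apart from $o(q^4)$ exceptions, the incidences between $X$ and $U^*$ lie on finitely many $\F$-varieties $\Z$ of flags. Each $\Z$ has dimension $4h$, dominates $X$ and a carrier $X'$ of $U^*$, and may be assumed to contain $\gg q^4$ flags whose line is a tangent.

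After Stein factorization and shrinking, there are quasi-finite maps $X_1\to X$ and $X_2\to X'$ such that $\Z\to X_1$ and $\Z\to X_2$ are surjective, with geometrically irreducible fibres of dimension $h$. Let $A$ be the operator from functions on $X_2$ to functions on $X_1$ that sums along $\Z$ and divides by $q$. Normalize inner products by $q^{-3}$. It suffices to show that $A1_{U^*}$ is within $o(1)$ in $L^2$ of a function that is constant on the parts of a finite definable partition.

Consider walks $v_0,\dots,v_{6h}$ along $\Z$ with $v_0\in X_1$. They form an $\F$-variety, and each vertex of a rational walk is asymptotically uniformly distributed. For a generic walk, let $d_i$ be the transcendence degree of $v_i$ over $\K(v_0)$. That of $(v_i,v_{i+1})$ is $d_i+h$, so $d_i\le d_{i+1}$.

Suppose that $d_i=d_{i+1}=d<3h$. In a positive proportion of rational walks, the line among $v_i,v_{i+1}$ is a tangent. Fixing a suitable rational $v_0$, we get an $\F$-variety of flags of dimension $d+h$ whose two projections have dimension $d$, and whose projection to $\Pi^*$ contains $\gg p^d$ tangents. This contradicts Lemma \ref{tight} for $U^*$. Therefore $d_{6h}=3h$.

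Outside a proper subvariety of $X_1\times X_1$, the number of walks with given ends is now $(e+o(1))q^{6h-3}$. Here $e$ is the number of components of the fibre that are $\F$-varieties, a bounded definable function. Apply (c) to the level sets of $e$. Let $g$ be $A1_{U^*}$ minus its averages on the resulting parts. Then $\langle(AA^*)^{3h}g,g\rangle=o(1)$, so $\|A^*g\|=o(1)$. Hence $\|g\|^2=\langle1_{U^*},A^*g\rangle=o(1)$.
\end{proof}

\begin{proposition}\label{single}
The unitals $U$ and $U^*$ have unique carriers $X$ and $X^*$, and differ from their sets of rational points in $o(q^3)$ points. Moreover $X^*=X^\vee=X^\sharp$.
\end{proposition}

\begin{proof}
Let $X$ be a carrier. By Lemma \ref{definable} and (b), there is an \'etale map $\pi$ from an $\F$-variety to the smooth locus of $X$ that sends almost all rational points into $U$. Let $g$ count rational preimages. By \eqref{tan}, $\R g=o(q)$ on almost all tangents. So by Lemma \ref{fourier}(ii), every carrier of $U^*$ contains $X^\vee$.

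If $P\in U$ has a rational preimage and $t_P$ is transversal to $X$ at $P$, then $\pi^{-1}(t_P)$ has a smooth rational point, and $\R g(t_P)\gg q$. So for $\gg q^3$ points $P$, some nonzero rational conormal vector annihilates $t_P$. All components of such a vector are nonzero, so $t_P\in X^\vee$. Thus $\dim X^\vee\ge3h$, and $X^\vee$ is the only carrier of $U^*$. It has $(1+o(1))q^3$ points and contains almost all tangents. The same holds dually. Lemma \ref{fourier} with $g=1_X$ then gives $X^\vee\subset X^\sharp\subset X^*$.
\end{proof}

In particular, \eqref{tan} shows that
\begin{equation}\label{few}
|X\cap t_P|=o(q)\quad\text{for almost all }P\in U.
\end{equation}

\begin{proposition}\label{product}
The map $P\mapsto t_P$ agrees almost everywhere with a generically finite rational map $X\dashrightarrow X^*$, and at a general point $P$ every conormal vector of $X$ annihilates $t_P$. The variety $X$ is the product of its projections $X_{\{i,i+h\}}$, for $0\le i<h$, and these are hypersurfaces.
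\end{proposition}

\begin{proof}
The flags determined by general conormal vectors of $X$ form an $\F$-variety that dominates $X$ and $X^*$. Almost all its rational points have the form $(P,t_P)$, so its dimension is $3h$. Its general fibre over $X$ is irreducible, hence a point. This proves the first assertion.

Let $m_i$ be the slopes of $t_P$, as rational functions on $X$. Put $\theta_i=dy_i-m_i\,dx_i$ and $\xi_i=\partial/\partial x_i+m_i\,\partial/\partial y_i$. The $\xi_i$ are tangent to $X$. The conormal vectors are the sums $\sum\lambda_i\theta_i$, with $\lambda$ in an $h$-dimensional space $\Lambda$ depending on $P$. Differentiating $\sum\lambda_i\theta_i=0$ on $X$ gives
\begin{equation}\label{sym}
\lambda_i\,\xi_l(m_i)=\lambda_l\,\xi_i(m_l).
\end{equation}
Up to sign, the matrix \eqref{sym} is the Hessian on $t_P$ of an equation of $X$ with differential $\sum\lambda_i\theta_i$. No nonzero combination of the $\xi_l$ kills all the $m_i$, because $P\mapsto t_P$ is generically finite.

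It suffices to show that two of the coordinates $\lambda_i$ are proportional on $\Lambda$. Indeed, the proportionality classes are the cosets of a subgroup of $\mathbb Z/n$, and there are at least $h$ of them. They are then the pairs $\{i,i+h\}$. Each pair supports a nonzero conormal vector, and comparing dimensions gives the product decomposition.

Suppose that no two coordinates are proportional. By \eqref{sym}, $\xi_l(m_i)=0$ for $l\ne i$, so $\kappa_i=\xi_i(m_i)\ne0$. At a rational point, the rational vectors of $\Lambda$ form an $\F_p$-subspace of $K$ of dimension $h$, again denoted by $\Lambda$. The equations of $X\cap t_P$ begin, up to a constant, with the $h$ quadratic forms $\Tr_{K/\F_p}(\lambda\kappa_0x^2)$, where $\lambda$ runs through a basis of $\Lambda$. Their differentials are independent at every $x\in K^*$. So a common zero in $K^*$ would give a smooth rational point on the blow-up of $X\cap t_P$ at $P$, and then $|X\cap t_P|\gg q$.

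By \eqref{few}, for almost all $P$ the nonzero elements of $\kappa_0^{-1}\Lambda^\perp$ are therefore nonsquares. Blokhuis \cite{Bl} proved, for odd $q$, that a $q$-subset of $\F_{q^2}$ that contains $0$ and $1$ and has only square differences is $\F_q$. Hence $\Lambda^\perp$, and with it $\Lambda$, is a line over $\F_q$. Then $\lambda_0$ and $\lambda_h$ are proportional at almost all points, a contradiction.
\end{proof}

\section{Proof of the classification}\label{end}

We have shown that $X$ is the Weil restriction of a threefold $S$ over $\F_q$. Geometrically, $S$ is an irreducible hypersurface of some bidegree $(d,d)$ in $\PP^2\times\PP^2$. From now on we number these two factors $0$ and $1$. \emph{Conjugation} means the $q$-Frobenius, which exchanges them. Likewise $X^*$ comes from a hypersurface $S^*$ of bidegree $(d^*,d^*)$.

Let $\tilde S\to S$ be a resolution over $\F_q$. By the proof of Proposition \ref{product}, the curve $S\cap t_P$ has a node at a general point $P$. By \eqref{few}, its two branches are conjugate for almost all rational $P$. Fix such a $P$ that is generic over a countable field of definition, and write $t_P=\ell_0\times\ell_1$. Let $C\subset\tilde S$ be the preimage of $t_P$.

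\begin{lemma}\label{node}
We have $C=W+W'$, where $W$ and $W'$ are conjugate and meet only at $P$, transversally.
\end{lemma}

\begin{proof}
The intersection complex of the cone over $X$ is an external tensor product. Since $X^\sharp=X^*$, the Fourier transform of the intersection complex of the cone over $S$ is supported on the cone over $S^*$. Stratify $\mathbb A^3\times\mathbb A^3$ according to which of the two vectors vanish, and integrate out the two scalars on the open stratum. This shows that the transform is built from the complex $\ell\mapsto R\Gamma(S\cap\ell,\mathrm{IC}_S)$ and from complexes that depend on only one of the two lines of $\ell$.

Consider the local system formed by $H^1$ of the smooth curves $\tilde S\cap\ell$. Each of its constituents therefore comes from one factor. As $S^*$ dominates both factors, the constituents are unramified along $S^*$. The local system is geometrically semisimple by Deligne's theorem, so it is unramified there too. Thus the Jacobians have good reduction at the generic point of $S^*$. The total space of the family is smooth, so the special fibre has no non-separating node \cite[Chapter 9]{BLR}. Hence $P$ separates the connected curve $C$, and conjugation exchanges the two sides.
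\end{proof}

\begin{proposition}\label{degree}
After possibly exchanging $U$ and $U^*$, we have $d\le2$. If $d=2$, the general curve $S\cap\ell$ is rational.
\end{proposition}

\begin{proof}
The preimage $\Sigma\subset\tilde S$ of $\ell_0\times\PP^2$ is a smooth irreducible surface. Let $\Gamma$ be a general fibre of $\Sigma\to\ell_0$. Then $\Gamma^2=0$ and $C^2=\Gamma C=d$. Put $a=\Gamma W$ and $b=CW$, where we may assume that $a\ge b$. By conjugation, $\Gamma W'=b$ and $CW'=a$. So
$$d=a+b,\qquad WW'=1,\qquad W^2=b-1,\qquad W'^2=a-1.$$
The Gram determinant of $W,W',\Gamma$ is $(a+b)^2-a^3-b^3$. By the Hodge index theorem it is nonnegative, so $(a,b)$ is one of $(1,0)$, $(1,1)$, $(2,1)$, $(2,2)$.

\noindent{\bf Case 1:} $d=4$. The index theorem gives $2W\equiv C$. A general pencil of lines in the second factor cuts out a pencil on $\Sigma$ with four transversal base points. It has $d^*$ members coming from $S^*$, each of the form $W_s+W_s'$. Every $W_s$ contains two base points. Since $W_sW_{s'}=1$, any two of these pairs share exactly one point. Hence $d^*\le3$, and we exchange $U$ and $U^*$.

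\noindent{\bf Case 2:} $d=3$. The index theorem gives $\Gamma\equiv2C-3W$. One component $W_1$ of $W$ maps isomorphically onto $\ell_1$. It moves with $\ell_1$, so it is nef. We have $W_1W=1-W_1W'\in\{0,1\}$ and $\Gamma W_1\ge0$. Hence $W_1W=0$ and $P\in W_1$. It follows that $W_1^2=0$ and $W\equiv W_1$. So $W_1$ is a fibre of a ruling of $\Sigma$, and the general section $\tilde S\cap\ell$ contained in $\Sigma$ is a section of this ruling. The conjugate of $W_1$ is a rational curve that dominates the base, so these sections are rational. Adjunction gives $K_\Sigma W=-2$ and $K_\Sigma C=-5$, whence $K_\Sigma\Gamma=-4$. Therefore $\Gamma$ has two numerically equivalent components. This contradicts $\Gamma C=3$.

\noindent{\bf Case 3:} $d=2$. The genus of a general section is $p_a(W)+p_a(W')=2p_a(W)$. It is at most $1$, since $S\cap\ell$ has bidegree $(2,2)$. So it is $0$.
\end{proof}

\begin{proposition}\label{model}
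In suitable affine coordinates, $S$ has the equation $y+y^q=Q(x)$ with $Q$ anisotropic.
\end{proposition}

\begin{proof}
As $P\mapsto t_P$ is generically finite, $S$ is not a union of products of two lines. So if $d=1$, it is given by a non-degenerate Hermitian form, and we are done.

Let $d=2$. A general curve $S\cap\ell$ is irreducible, rational and of bidegree $(2,2)$, so it has exactly one singular point. These points sweep out an irreducible surface $D$, defined over $\F_q$, along which $S$ is singular. If $H_0,H_1$ are the two line classes, then $H_0H_1D=1$ and $H_0^2D=H_1^2D$. By the index theorem, the last number is $0$ or $1$. If it is $1$, then $H_0\equiv H_1$ on $D$, and $D$ is the graph of a projectivity, which we may take to be the diagonal. A form of bidegree $(2,2)$ that is singular along the diagonal is a quadratic form in the cross product $P_0\times P_1$. Then $S$ would be a union of products of lines. So $H_0^2D=0$, and $D$ is the product of a line and its conjugate.

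Take this line as the line at infinity. Then $S$ is an affine quadric $Q_0+L=0$ over $\F_q$ in $K^2$, where $L$ is affine linear over $\F_q$. Write $Q_0=H+A+A^q$, with $H$ Hermitian and $A\ne0$ a quadratic form over $K$. Since at most $q+1$ tangents are parallel, the nodes with conjugate branches show that $Q_0$ is anisotropic on almost all lines $Kv$. This means that $H^2-4A^{q+1}$ is a nonzero square in $\F_q$ at almost all $v$. By (a), it is the square of a Hermitian form $G$. From $(H-G)(H+G)=4A^{q+1}$ and unique factorization, we get
$$H-G=2c_1\alpha^{q+1},\qquad H+G=2c_2\beta^{q+1},\qquad A=\lambda\alpha\beta,$$
where $\alpha,\beta$ are linear over $K$, $c_1,c_2\in\F_q^*$, and $\lambda^{q+1}=c_1c_2$. Hence
$$Q_0=c_1\bigl(\alpha+(\lambda\beta)^q/c_1\bigr)^{q+1}.$$
So $Q_0$ has a radical $R$ of dimension two over $\F_q$, and is anisotropic modulo $R$.

If $L$ were constant along $R$, all sections by lines transversal to $R$ would be isomorphic to one smooth conic, and none would have a node. So the linear part of $L$ has a one-dimensional kernel $\F_qv$ on $R$, and $S$ is invariant under translation by $\F_qv$. Suppose that $R\ne Kv$. On each line parallel to $v$, the equation of $S$ is then a quadratic polynomial in one variable over $\F_q$. So almost all points of $S$ lie on such lines that contain $2q$ points of $S$. This is impossible, since almost all points of $S$ belong to $U$. Thus $R=Kv$, and an affine change of coordinates gives the stated equation.
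\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class of orthogonal Buekenhout--Metz unitals is closed under duality. So we may assume that $X$ is as in Proposition \ref{model}, and it suffices to show that $U=U_Q$.

Let $\ell_\infty$ be the line at infinity. Completing the square shows that the pencil of an affine point outside $U_Q$ meets $S^*$ transversally, in a smooth conic with $q+1$ rational points. So $E(X^*)\subset X\cup\ell_\infty$. Suppose that $U\not\subset X\cup\ell_\infty$. Proposition \ref{piece} gives a piece $Y\not\subset X\cup\ell_\infty$. As $X$ is the only carrier of $U$, we have $\dim Y<3h$. As $X^*$ is the only carrier of $U^*$, this contradicts Proposition \ref{except}.

Therefore $U\subset U_Q\cup\ell_\infty$, and $|U_Q\setminus U|=|U\setminus U_Q|\le q+1$. A point of $U_Q\setminus U$ would lie on $q+1$ tangents of $U$. At least $q$ of these are secants of $U_Q$, and each such secant contains at least $q-1$ further points of $U_Q\setminus U$. This is too many. Hence $U=U_Q$, contrary to our choice of $U$.
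\end{proof}

\begin{remark}
The proof gives no explicit value for $p_0(h)$, and Question \ref{q} remains open when $h$ is large compared with $p$. Some condition on the characteristic is needed in Theorem \ref{main}, because the unitals coming from Tits ovoids are not of the form \eqref{BM}. It would be interesting to know whether the conclusion holds for every odd $q$.
\end{remark}

\end{document}
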